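\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{A sharp existence criterion for pure bubble type II blow-up solutions to the 3D energy critical wave equation without symmetry}
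\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A type II blow-up solution of the focusing energy-critical wave equation is called pure if it leaves no radiation at the blow-up time. Shen proved that no radial solution in dimension three is pure. We show that pure solutions do exist without symmetry, with any number $N\geq 2$ of bubbles. More precisely, $N$ ground states with distinct velocities can collide and disappear without radiation if and only if the largest eigenvalue of an explicit Lorentz invariant matrix is at least $1/2$. For bubbles of equal sign and comparable size we also determine the blow-up rate. By time reversal, the equation has nonzero weak solutions that are bounded in the energy space and have zero initial data.
\end{abstract}

\section{Introduction}

\subsection{Background}

We study real solutions, with no symmetry assumption, of the quintic wave equation
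\[
 \partial_t^2u-\Delta u=u^5,\qquad x\in\Rm^3,\qquad \vec u=(u,u_t)\in\cH=\dot H^1\times L^2.\qquad\hbox{(CP1)}
\]
The conserved energy
\[
 E(\vec u)=\int_{\Rm^3}\Big(\frac12|\nabla u|^2+\frac12u_t^2-\frac16u^6\Big)\dd x
\]
is unchanged by the scaling $u\mapsto\lambda^{-1/2}u(x/\lambda,t/\lambda)$.

\paragraph{Ground states} Let $W(x)=(1/3+|x|^2)^{-1/2}$, $W_\lambda=\lambda^{-1/2}W(\cdot/\lambda)$ and $E_0=E(W,0)$. Lorentz transformations turn these stationary solutions into travelling waves. For $|\ell|<1$ put $\gamma_\ell=(1-|\ell|^2)^{-1/2}$, and let $S_\ell$ be the linear map that multiplies the component along $\ell$ by $\gamma_\ell$. The bubble with velocity $\ell$, size $\lambda$ and centre $x_0$ is
\[
 \bW(\ell,\lambda,x_0)=(f,-\ell\cdot\nabla f),\qquad f(x)=W_\lambda\big(S_\ell(x-x_0)\big).
\]
Its energy is $\gamma_\ell E_0$.

\paragraph{Type II blow-up} A finite time blow-up solution is of type II if it stays bounded in $\cH$. Duyckaerts-Jia-Kenig-Merle \cite{DJKM} proved that, along a sequence of times, such a solution splits into concentrating travelling waves, a fixed element of $\cH$ called the radiation, and a vanishing error. For radial solutions the splitting holds for all times, by Duyckaerts-Kenig-Merle \cite{DKM}, and contains exactly one bubble, by Shen \cite{S2}.

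\paragraph{Known examples} One-bubble blow-up was constructed by Krieger-Schlag-Tataru \cite{KST} and Krieger-Schlag \cite{KS}. Kadar \cite{K2} constructed solutions in which several ground states with distinct velocities reach the same blow-up point. In his construction the radiation on the light cone is adjusted to the desired behaviour of the bubbles. Chen-Holmer-Shen \cite{CHS} obtained two concentric sign-changing bubbles on a nonzero stationary background. Multi-bubbles without radiation are known in infinite time; see for instance \cite{J2,JM,K1,MM}. For the mass-critical Schr\"odinger equation, Martel-Rapha\"el \cite{MR} found blow-up driven by the interaction of colliding bubbles.

\subsection{Main topic and result}

Must a type II blow-up solution leave some radiation behind? Shen \cite{S1} proved that the answer is yes for radial solutions; the one-bubble case goes back to \cite{DM,J1}. We show that the answer is no in general, and we find all the configurations of distinct velocities for which ground states can blow up without radiation.

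We reverse time, so that blow-up occurs at the origin as $t\to0^+$. Let $\ell=(\ell_1,\dots,\ell_N)$ be distinct points of the open unit ball, and write $\gamma_j=\gamma_{\ell_j}$. A solution $u$ on an interval $(0,T]$ is a \emph{pure $N$-bubble blow-up solution} with velocities $\ell_j$ and signs $\zeta_j\in\{\pm1\}$ if there are functions $\lambda_j(t)>0$ and $x_j(t)\in\Rm^3$ such that
\begin{equation}\label{pure}
 \Big\|\vec u(t)-\sum_{j=1}^N\zeta_j\bW(\ell_j,\lambda_j,x_j)\Big\|_{\cH}+\sum_{j=1}^N\Big(\frac{\lambda_j}{t}+\Big|\frac{x_j}t-\ell_j\Big|\Big)
\end{equation}
tends to zero as $t\to0^+$. Such a solution is bounded in $\cH$ and tends to zero weakly but not strongly. It is therefore a type II blow-up solution with zero radiation.

The relative speed of two velocities $p,q$ is $\tanh d(p,q)$, where
\begin{equation}\label{dist}
 \cosh d(p,q)=\gamma_p\gamma_q(1-p\cdot q).
\end{equation}
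With $d_{ij}=d(\ell_i,\ell_j)$ we define the symmetric matrix $\Gamma_\nu(\ell)$ by
\[
 \Gamma_\nu(\ell)_{ij}=\frac{e^{-\nu d_{ij}}}{\sinh d_{ij}}\quad(i\neq j),\qquad\Gamma_\nu(\ell)_{ii}=0.
\]
Its largest eigenvalue is nonnegative, continuous and nonincreasing in $\nu$. Hence there is exactly one number $\nu(\ell)\geq0$ at which this eigenvalue equals $\nu$.

\begin{theorem}\label{main}
A pure $N$-bubble blow-up solution with distinct velocities $\ell_1,\dots,\ell_N$ exists if and only if $\nu(\ell)\geq1/2$, that is, if and only if the largest eigenvalue of $\Gamma_{1/2}(\ell)$ is at least $1/2$. In that case there is such a solution with all signs positive and with comparable sizes $\lambda_1\simeq\dots\simeq\lambda_N$.
\end{theorem}

The same number gives the blow-up rate.

\begin{theorem}\label{rate}
Let $u$ be a pure $N$-bubble blow-up solution with distinct velocities, equal signs and comparable sizes. Let $\nu=\nu(\ell)$ and let $c$ be the positive unit eigenvector of $\Gamma_\nu(\ell)$. Then
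\[
 \lambda_j(t)=\big(c_j^2+o(1)\big)\Big(\frac t{\gamma_j}\Big)^{2\nu}\Theta(t),\qquad t\to0^+,
\]
where $\Theta$ is slowly varying at $0$ and independent of $j$. In particular $\lambda_j(t)=t^{2\nu+o(1)}$. If $N=2$, the assumptions on the signs and sizes hold automatically.
\end{theorem}

Read forward in time, Theorem \ref{main} says that solitons can be created from nothing.

\begin{corollary}\label{nonunique}
There is a nonzero distributional solution of (CP1) on $\Rm^3\times(-\infty,1)$ such that $\vec u$ is bounded and weakly continuous in $\cH$, and $u$ is supported in the cone $\{|x|\leq t\}$.
\end{corollary}

\begin{remark}
For two bubbles the criterion reads $\sinh d_{12}\leq2e^{-d_{12}/2}$. Thus a pure two-bubble blow-up with distinct velocities occurs exactly when the signs agree and the relative speed is at most
\[
 \frac{2x_*}{2x_*+1}\approx0.769,\qquad\text{where }x_*^4=4x_*+1,\ x_*>0.
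\]
The exponent solves $\nu\sinh d_{12}=e^{-\nu d_{12}}$, so every value $2\nu\in[1,\infty)$ occurs. For general $N$ the criterion holds as soon as one pair satisfies it. Hence every $N\geq2$ occurs, while $N=1$ does not.
\end{remark}

\begin{remark}
The necessity in Theorem \ref{main} assumes nothing about signs, relative sizes or extra regularity. We do not treat repeated velocities or excited states, and for $N\geq3$ we do not decide which patterns of mixed signs occur.
\end{remark}

\subsection{General idea}

\paragraph{A Lyapunov functional} In the variables $s=\log t$ and $y=x/t$, the equation becomes a damped wave equation on hyperbolic space, with the bubbles almost at rest at the points $\ell_j$. It has a decreasing functional $\cE$, used by Kenig-Merle \cite{KM} to exclude self-similar blow-up. A pure solution has no flux through the cone, and we deduce that $\cE\leq NE_0$. Let $a_j$ be the signed square root of the size of the $j$-th bubble in these variables. Then
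\[
 \cE\approx NE_0+2\pi\,a\cdot\big(\tfrac12-\Gamma_{1/2}\big)a+\text{a coercive term}.
\]
The matrix here is the one found by Bahri-Li-Rey \cite{BLR} for the critical elliptic equation, in the case of a ball. This gives the necessary condition. It also bounds the error by $|a|$.

\paragraph{The virial identity} An error of size $|a|$ is as large as the interaction between the bubbles, so we cannot treat it as a perturbation. We divide the solution by $|a|$ and take a weak limit instead. The limit is the retarded field of $N$ point charges $A_j(s)$. The virial identity, which is also the last step in \cite{S1}, then gives
\[
 A_i\Big(A_i'+\frac12A_i-\sum_{j\neq i}(\Gamma_{1/2})_{ij}A_j(s-D_{ij})\Big)\geq0,
\]
where $D_{ij}$ is the travel time of light. Indeed, the left side is a multiple of the kinetic energy trapped in the $i$-th bubble. Positive charges are therefore a supersolution of a cooperative delay system, whose growth rate is $\nu(\ell)-1/2$. The use of retarded time for the sizes, and their coupling at leading order, appear in Kadar's ansatz \cite{K2}.

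\paragraph{The construction} We start from very small bubbles with $\cE<NE_0$ and solve away from the vertex. The inequality above keeps the sizes comparable and makes them grow. We remove the unstable modes by the topological argument of C\^ote-Martel-Merle \cite{CMM} and pass to a limit, as in \cite{Me,J2}. When $\nu(\ell)=1/2$ the growth rate vanishes. In this case we show that the attraction between the bubbles moves the velocities into the region $\nu>1/2$.

\subsection{Structure of this work}

Section 2 collects preliminary results. Section 3 treats solutions close to a sum of bubbles, and Section 4 proves the necessary condition. In Section 5 we derive the delay system and prove Theorem \ref{rate}. Section 6 contains the construction.

\section{Preliminary results}

\paragraph{Notations} The configuration $\ell$ is fixed, and implicit constants may depend on it. We write $\Box=\partial_t^2-\Delta$, $\Lambda=x\cdot\nabla+1/2$, and $\nabla_{\!\perp}$ for the angular part of the Euclidean gradient. For a configuration $p=(p_1,\dots,p_N)$ we put $\Gamma(p)=\Gamma_{1/2}(p)$ and $k(p)=\nu(p)-1/2$. The largest eigenvalue of $\Gamma(p)$ is $\varrho(p)$, with positive unit eigenvector $\be(p)$. By the Perron-Frobenius theorem this eigenvalue is simple, and $\varrho$, $\be$, $k$ are smooth. The numbers $k(p)$ and $\varrho(p)-1/2$ have the same sign.

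\subsection{Local theory}

Except in Corollary \ref{nonunique}, a solution on an interval $I$ satisfies $\vec u\in C(I;\cH)$ and $u\in L^5_{\rm loc}(I;L^{10})$. We use the standard Cauchy theory, for which see \cite{KM}: local well-posedness, finite speed of propagation, and the global bound $\|\vec u\|_{L^\infty\cH}+\|u\|_{L^5L^{10}}\lesssim\|\vec u(0)\|_\cH$ for small data. Multiplier identities hold by approximation with smooth solutions.

We also need two consequences of this theory. First, there is $\eta_*>0$ such that a solution staying within $\eta_*$ of a compact subset of $\cH$ on a bounded interval has its $L^5L^{10}$ norm bounded in terms of that set and interval. This holds because the free evolution of such data is small in $L^5L^{10}$ on intervals of a fixed length. In particular the solution can be continued. Second, a sequence of solutions bounded in $L^\infty\cH\cap L^5L^{10}$ has a subsequence converging weakly in $\cH$, at every time, to a solution. This follows from Rellich's theorem.

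\subsection{Similarity variables}

For $|x|<t$ put
\[
 s=\log t,\quad y=\frac xt,\quad m=1-|y|^2,\quad\tau=tm^{1/2},\quad v=t^{1/2}u,\quad w=\tau^{1/2}u=m^{1/4}v.
\]
We regard the unit ball as the Klein model of the hyperbolic space $\Hy$. The inverse metric is $m(\delta_{ik}-y_iy_k)$, the volume is ${\rm d}V=m^{-2}{\rm d}y$, and the distance is \eqref{dist}. Lorentz transformations act by isometries, and ${\rm d}x\dd t=\tau^4\dd V\dd s$. Gradients, norms and pairings of functions on $\Hy$ refer to this metric; the Euclidean gradient in $y$ is $\nabla_y$.

Let $P=-\Delta_\Hy-3/4$. Since $-\Delta_\Hy\geq1$, we have $\la Pf,f\ra\simeq\|f\|_{H^1}^2$. In the time $\sigma=\log\tau$ one has $\tau^{5/2}\Box u=(\partial_\sigma^2+\partial_\sigma+P)w$. Now $s=\sigma+\varphi(y)$ with $\varphi=-\frac12\log m$, and $b=\nabla\varphi$ has length $|y|<1$. Hence
\begin{equation}\label{weq}
 \tau^{5/2}\Box u=mw_{ss}-2b\cdot\nabla w_s+(1-\dv b)w_s+Pw,
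\end{equation}
and (CP1) says that this equals $w^5$. We define
\[
 \|(f,g)\|_X^2=\la Pf,f\ra+\int mg^2\dd V,\qquad\cE(s)=\frac12\|(w,w_s)\|_X^2-\frac16\int w^6\dd V.
\]
From $Pm^{1/4}=\frac34m^{5/4}$ we get
\begin{equation}\label{KMform}
 \|(w,w_s)\|_X^2=\int_{|y|<1}\Big(v_s^2+|\nabla_{\!\perp}v|^2+m|\partial_{|y|}v|^2+\frac34v^2\Big)\frac{{\rm d}y}{m^{1/2}}.
\end{equation}
This is clear for compactly supported $w$ and extends to $w\in H^1(\Hy)$ by density. If $v\in H^1_0(|y|<1)$ and the right side is finite, then $w\in H^1(\Hy)$ by Hardy's inequality. When $w$ is compactly supported in $\Hy$, multiplying \eqref{weq} by $w_s$ gives the identity of \cite{KM}:
\begin{equation}\label{lyap}
 \cE(s_2)+\int_{s_1}^{s_2}\|w_s\|_{L^2}^2\dd s=\cE(s_1).
\end{equation}

\begin{lemma}\label{sobolev}
If $v\in H^1_0(|y|<1)$ and $w=m^{1/4}v$, then $\int w^6\dd V\lesssim\|\nabla_yv\|_{L^2({\rm d}y)}^4\|w\|_{H^1}^2$.
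\end{lemma}
\begin{proof}
On $|y|\leq1/2$ this is the Sobolev inequality. On a sphere $\Sigma$ of radius in $(1/2,1)$, apply $W^{1,1}(\Sigma)\subset L^2(\Sigma)$ to $v^3$. This gives
\[
 \int_\Sigma v^6\lesssim\int_\Sigma v^4\int_\Sigma(|\nabla_{\!\perp}v|^2+v^2).
\]
By the trace inequality $\int_\Sigma v^4\lesssim\|\nabla_yv\|_{L^2}^4$. Multiply by $m^{-1/2}$, integrate in the radius and use \eqref{KMform}.
\end{proof}

\paragraph{Bubbles on $\Hy$} Let $p\in\Hy$ and $d=d(y,p)$. The function $G_p=e^{-d/2}/\sinh d$ satisfies $PG_p=4\pi\delta_p$. In the conformal ball model centred at $p$, with radius $r=2\tanh(d/2)<2$, the map $f\mapsto\cosh(d/2)f$ turns $\la Pf,f\ra$ and $\int f^6\dd V$ into the Euclidean Dirichlet and $L^6$ integrals. Following Rey \cite{Rey}, we use the projected bubble
\[
 B_{\mu,p}=\frac{W_\mu(r)-W_\mu(2)}{\cosh(d/2)},\qquad U_{\mu,p}=\frac{W_\mu(r)}{\cosh(d/2)}.
\]
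The following facts are read off from these formulas:
\begin{equation}\label{Bfacts}
 PB_{\mu,p}=U_{\mu,p}^5,\qquad0\leq U_{\mu,p}-B_{\mu,p}\lesssim\mu^{1/2}e^{-d/2},\qquad0\leq B_{\mu,p}\leq\mu^{1/2}G_p.
\end{equation}
As $\mu\to0$, $\mu^{-1/2}B_{\mu,p}$ tends to $G_p$ in $L^2$, and in $H^1$ away from $p$. Both $\mu^{-1/2}B_{\mu,p}^5$ and $\mu^{-1/2}U_{\mu,p}^5$ tend to $4\pi\delta_p$, and $\|B_{\mu,p}^4\|_{L^{6/5}}\lesssim\mu^{1/2}$. In the coordinate
\begin{equation}\label{xi}
 \xi=\mu^{-1}\gamma_pS_p(y-p)
\end{equation}
the metric at $p$ is $\mu^2|{\rm d}\xi|^2$, and $b(p)\cdot\nabla=\mu^{-1}p\cdot\nabla_\xi$. On compact sets,
\begin{equation}\label{inner}
 B_{\mu,p}=\mu^{-1/2}W(\xi)+R,\qquad|R|+(\mu+d)|\nabla R|+\mu|\partial_{\mu,p}R|\lesssim\mu^{1/2}.
\end{equation}

\subsection{The linearized operator}

We recall the spectral properties of $\cL=-\Delta-5W^4$ on $\Rm^3$; see \cite{DM,Rey}. Its kernel in $\dot H^1$ is spanned by $Z_0=\Lambda W$ and $Z_i=\partial_iW$, $i=1,2,3$. Its quadratic form has Morse index one. The negative eigenvalue $-\kappa^2$ has a smooth eigenfunction $Y$, which is $O(e^{-\kappa|\xi|})$ together with its derivatives.

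Fix $\Phi_0,\dots,\Phi_3\in C_c^\infty(\Rm^3)$ with $\la\Phi_i,Z_l\ra=\delta_{il}$. For $|p|<1$ the functions $\psi_p^\pm=e^{\pm\kappa p\cdot\xi}Y$ decay exponentially and satisfy
\begin{equation}\label{psi}
 \big(m(p)\kappa^2\pm2\kappa\,p\cdot\nabla+\cL\big)\psi_p^\pm=0.
\end{equation}
The next lemma is a form of the coercivity used by Martel-Merle \cite{MM}.

\begin{lemma}\label{core}
Let $(f,g)\in\cH$ satisfy $\la f,\Phi_i\ra=0$ for all $i$, and $m(p)\la g,\psi_p^\pm\ra\mp\kappa^{-1}\la f,\cL\psi_p^\pm\ra=0$ for both signs. If $Q(f,g)=\la\cL f,f\ra+m(p)\|g\|_{L^2}^2\leq0$, then $(f,g)=0$.
\end{lemma}
\begin{proof}
The last two conditions say that $(f,g)$ is $Q$-orthogonal to $n^\pm=(\mp\psi_p^\pm/\kappa,\psi_p^\pm)$. By \eqref{psi} we have $Q(n^\pm)=0$, and these two vectors are independent modulo $\ker Q$. Since $Q$ has index one, their span contains a negative vector. On the orthogonal complement of that vector, $Q$ is nonnegative and vanishes only on $\ker Q$. So $g=0$ and $f\in\operatorname{span}\{Z_i\}$, which forces $f=0$.
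\end{proof}

\subsection{A delay system}

For a configuration $p$ with $N\geq2$ put
\[
 D_j(y)=d(y,p_j)+\varphi(y)-\varphi(p_j),\qquad D_{ij}=D_j(p_i).
\]
Since $|\nabla\varphi|<1$, we have $D_{ij}>0$ for $i\neq j$. Define
\[
 (\cM A)_i(s)=A_i'(s)+\frac12A_i(s)-\sum_{j\neq i}\Gamma_{ij}(p)A_j(s-D_{ij}).
\]
If $c$ is the positive unit eigenvector of $\Gamma_{\nu(p)}(p)$, then $A_j^*(s)=c_je^{k(p)(s-\varphi(p_j))}$ solves $\cM A^*=0$.

\begin{lemma}\label{delay}
There are $D,c_1>0$, uniform for $p$ near $\ell$, with the following property. Let $A\geq0$ be continuous on $(-\infty,0]$, and let $\cM A\geq0$ on $(s_0,0)$. Then for $s_0\leq s'\leq s\leq0$,
\begin{align}
 A_i(s)&\geq e^{-(s-s')/2}A_i(s'),\label{H1}\\
 \min_iA_i(s)&\geq c_1e^{k(p)(s-s')}|A(s')|\qquad\text{if }s-s'\geq D.\label{H2}
\end{align}
If $s_0=-\infty$ and $\cM A=0$, then $A$ is a multiple of $A^*$.
\end{lemma}
\begin{proof}
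Dropping the sum in $\cM$ gives \eqref{H1}. Take $D\geq1+\max D_{ij}$. For $s\in[s'+D,s'+2D]$, integrate the $i$-th inequality over $[s-1,s]$ and use \eqref{H1}. This gives $A_i(s)\gtrsim A_j(s')$ for all $i,j$. Moreover, a supersolution that is nonnegative on an interval of length $D$ stays nonnegative, by induction in steps of length $\min D_{ij}$. Applying this to $A$ minus a multiple of $A^*$ proves \eqref{H2}.

For the last claim, subtract the largest multiple of $A^*$ that lies below $A$. We may then assume $\inf_{i,s}A_i/A_i^*=0$. By \eqref{H2}, for every $\epsilon>0$ we have $A\leq\epsilon A^*$ near $-\infty$. By comparison this holds everywhere, so $A=0$.
\end{proof}

\section{Solutions close to a sum of bubbles}

In this section $u$ is a solution supported in $\{|x|\leq t\}$, and the signs $\zeta_j$ are arbitrary. Let $\bd(s)$ be the infimum of \eqref{pure} over all $\lambda_j,x_j$ at time $t=e^s$. It is continuous in $s$. We assume $\bd\leq\eta_0$ for a small constant $\eta_0$, and $o(1)$ denotes a quantity that tends to zero with $\bd$. Fix cut-off functions $\chi_j\in C_c^\infty(\Hy)$ with disjoint supports and $\chi_j=1$ near $\ell_j$. Fix a compact ball $K\subset\Hy$, centred at $0$, whose interior contains these supports.

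\subsection{Modulation}

Given $(\mu_j,p_j)$, let $\xi_j$ be the coordinate \eqref{xi}, and put $[f]_j=\chi_j\mu_j^{-3/2}f(\xi_j)$. We write
\[
 B_j=B_{\mu_j,p_j},\quad B=\sum_j\zeta_jB_j,\quad\ve=w-B,\quad\ve_j=w-\zeta_jB_j,\quad a_j=\zeta_j\mu_j^{1/2}.
\]
We choose $(\mu_j,p_j)$, separately for each $j$, so that
\begin{equation}\label{orth}
 \la\ve_j,[\Phi_i]_j\ra=0,\qquad i=0,\dots,3.
\end{equation}
By \eqref{inner}, $\tau^{-1/2}B_j$ is close to the first component of $\bW(\ell_j,\mu_jt/\gamma_j,tp_j)$ in $\dot H^1\cap L^6$ on $tK$. Also, the matrix $\la\partial_{\mu_j,p_j}B_j,[\Phi_i]_j\ra$ is uniformly invertible. The implicit function theorem, applied at the scale of the bubble, therefore gives a locally unique solution of \eqref{orth}. It depends continuously on $u(t)$ and is $C^1$ in $s$. For any parameters along which \eqref{pure} tends to zero,
\begin{equation}\label{lambda}
 \lambda_j=(1+o(1))\mu_jt/\gamma_j,\qquad x_j=tp_j+o(\lambda_j).
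\end{equation}
Since $v_s=t^{1/2}(tu_t+\Lambda u)$, we also have $p=\ell+o(1)$ and
\[
 \cN:=|a|+\|\ve\|_{H^1(K)}+\|w_s\|_{L^2(K)}=o(1).
\]
The unstable and stable components $h=(h^+,h^-)\in\Rm^{2N}$ are
\begin{equation}\label{hdef}
 h_j^\pm=\la mw_s,[\psi^\pm_{p_j}]_j\ra\mp\frac1{\kappa\mu_j}\la\ve_j,[\cL\psi^\pm_{p_j}]_j\ra.
\end{equation}

\begin{lemma}\label{ode}
We have $|\mu_j'|+|p_j'|\lesssim\cN$ and $\big|(h_j^\pm)'\mp\kappa\mu_j^{-1}h_j^\pm\big|\lesssim\mu_j^{-1}\cN^2$.
\end{lemma}
\begin{proof}
We omit the index $j$ on $\mu$, $p$ and the brackets. On the support of $\chi_j$ we have $\|\ve_j\|_{H^1}\lesssim\cN$. For the test functions in question, $\|[f]\|_{L^{6/5}}\lesssim\mu$, $\|[f]\|_{L^2}\lesssim1$ and $\|[f]\|_{L^6}\lesssim\mu^{-1}$. A derivative in $s$ costs a factor $(|\mu'|+|p'|)/\mu$. Differentiating \eqref{orth} gives $|\mu'|+|p'|\lesssim\cN+\cN(|\mu'|+|p'|)$, which is the first claim.

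Now differentiate \eqref{hdef}, writing $\psi=\psi_p^\pm$. Derivatives falling on the test functions or on $\mu^{-1}$ contribute $O(\cN^2/\mu)$. By \eqref{inner} and $\la Z_i,\cL\psi\ra=0$, the term containing $\partial_sB_j$ is $O(\cN)$. For $mw_{ss}$ we use \eqref{weq} and the following bounds on the support of $\chi_j$:
\begin{gather*}
 \|w^5-\zeta_jPB_j-5B_j^4\ve_j\|_{L^{6/5}}\lesssim\cN^2,\qquad\|(P-5B_j^4)[\psi]-\mu^{-2}[\cL\psi]\|_{L^{6/5}}\lesssim1,\\
 \|(2b\cdot\nabla+1+\dv b)[\psi]-\mu^{-1}[2p\cdot\nabla\psi]\|_{L^2}\lesssim1.
\end{gather*}
The first follows from \eqref{Bfacts}. The others follow by freezing the coefficients at $p$, which makes a relative error $O(\mu)$. Since $\mu\leq\cN^2$, we obtain
\[
 (h^\pm_j)'=\mu^{-1}\la w_s,[-2p\cdot\nabla\psi\mp\kappa^{-1}\cL\psi]\ra-\mu^{-2}\la\ve_j,[\cL\psi]\ra+O(\cN^2/\mu).
\]
By \eqref{psi} the function in the first bracket is $\pm\kappa m(p)\psi$. This proves the second claim.
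\end{proof}

\subsection{Expansion of the Lyapunov functional}

Let $J(f)=\frac12\la Pf,f\ra-\frac16\int f^6\dd V$. In the conformal model, using $\int W_\mu^5=4\pi\mu^{1/2}$ and $W_\mu(2)\sim\mu^{1/2}/2$, we find $J(B_j)=E_0+\pi\mu_j+o(\mu_j)$. For $i\neq j$, both $\la PB_i,B_j\ra$ and $\la B_i^5,B_j\ra$ are asymptotic to $4\pi|a_ia_j|\Gamma_{ij}(p)$. The remaining cross terms are bounded by $\sum_{i\neq j}\int B_i^4B_j^2\lesssim|a|^4$. Thus, as $a\to0$ and uniformly for $p$ near $\ell$,
\begin{equation}\label{JB}
 J(B)=NE_0+2\pi\,a\cdot\big(\tfrac12-\Gamma(p)\big)a+o(|a|^2),\qquad\|PB-B^5\|_{L^{6/5}}\lesssim|a|^2.
\end{equation}
The second estimate follows from \eqref{Bfacts}.

For $(f,g)\in X$ put $\cQ(f,g)=\|(f,g)\|_X^2-5\int B^4f^2\dd V$. Let $\cR(f,g)$ be the sum of the squares of the numbers $\mu_j^{-1}\la f,[\Phi_i]_j\ra$ and of the expressions \eqref{hdef} with $(f,g)$ in place of $(\ve_j,w_s)$.

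\begin{lemma}\label{energy}
If $\eta_0$ is small, then $\cQ+C\cR\geq c\|\cdot\|_X^2$ on $X$ for some constants $c,C>0$. If $z=(\ve,w_s)\in X$, then $\cR(z)\lesssim|h|^2+|a|^4$ and
\begin{equation}\label{expansion}
 \cE=NE_0+2\pi\,a\cdot\big(\tfrac12-\Gamma(p)\big)a+\tfrac12\cQ(z)+o(1)\big(|a|^2+\|z\|_X^2\big).
\end{equation}
Consequently, with new constants,
\begin{equation}\label{key}
 (NE_0-\cE)+c\|z\|_X^2+2\pi\,a\cdot\big(\tfrac12-\Gamma(p)\big)a\leq o(1)|a|^2+C|h|^2.
\end{equation}
\end{lemma}
\begin{proof}
Suppose the first claim fails. Then there are parameters with $a\to0$, $p\to\ell$, and unit vectors $(f,g)\in X$, such that $\limsup\cQ\leq0$ and $\cR\to0$. Let $(f_j,g_j)\in\cH$ be a weak limit of $(\mu_j^{1/2}f,\mu_j^{3/2}g)$ in the coordinate $\xi_j$. The density in \eqref{KMform} is nonnegative, so
\[
 \sum_j\big(\|\nabla f_j\|_{L^2}^2+m(\ell_j)\|g_j\|_{L^2}^2\big)\leq1\leq\lim5\int B^4f^2\dd V=5\sum_j\int W^4f_j^2.
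\]
Each $(f_j,g_j)$ satisfies the orthogonality conditions of Lemma \ref{core}. Hence all of them vanish, which contradicts the display.

The bound on $\cR(z)$ follows from \eqref{orth}, since $|\ve-\ve_j|\lesssim|a|$ on the support of $\chi_j$ and $\|[f]_j\|_{L^1}\lesssim\mu_j^{3/2}$.

To prove \eqref{expansion} we expand $J(B+\ve)$. The linear term is $O(|a|^2\|\ve\|_{H^1})$ by \eqref{JB}. With $\chi=\sum\chi_j$, write $\ve=(w-\chi B)-(1-\chi)B$. The second part is $O(|a|)$ in $H^1$. The function $m^{-1/4}(w-\chi B)$ is $o(1)$ in $H^1_0(|y|<1)$. Lemma \ref{sobolev} thus gives $\int\ve^6\leq o(1)(|a|+\|\ve\|_{H^1})^2$. The same bound holds for $\int|B\ve|^3\leq(\int B^4\ve^2)^{3/4}(\int\ve^6)^{1/4}$. These two integrals control all terms of order three and higher.
\end{proof}

\section{The necessary condition}

\begin{proposition}\label{purebounds}
A pure $N$-bubble blow-up solution is supported in $\{|x|\leq t\}$. For almost every $s$ near $-\infty$ we have $z(s)\in X$ and
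\begin{equation}\label{purelyap}
 \cE(s)+\int_{-\infty}^s\|w_s\|_{L^2}^2\leq NE_0.
\end{equation}
Moreover $|h(s)|=O(|a(s)|^2)$ as $s\to-\infty$.
\end{proposition}
\begin{proof}
\emph{Step 1: the support.} Write $K=\{|y|\leq1-2\theta\}$ and $\chi=\sum\chi_j$. The data $(1-\chi(x/t_1))\vec u(t_1)$ tend to zero in $\cH$ as $t_1\to0$. The small solution with these data agrees with $u$ for $t\geq t_1$ and $|x|>t-2\theta t_1$. Letting $t_1\to0$ shows that $u=0$ for $|x|>t$.

\emph{Step 2: good times.} By the linear energy estimate, the flux of this small solution through any outgoing cone is $o(1)$. That is, uniformly in $0<r<2\theta t_1$,
\[
 \int_{t_1}^{2t_1}\int_{|x|=t-r}\big(|u_t+u_r|^2+|\nabla_{\!\perp}u|^2\big)\dd S\dd t=o(1).
\]
On this cone $m^{-1/2}\lesssim(t_1/r)^{1/2}$, which is integrable in $r$. We also have
\[
 v_s=t^{1/2}\big(t(u_t+u_r)-(t-|x|)u_r+u/2\big).
\]
Together with Hardy's inequality, this shows that the part of \eqref{KMform} over $|y|>1-\theta$ has mean $o(1)$ on $t_1<t<2t_1$. On $|y|\leq1-\theta$ the weight is bounded, and \eqref{pure} applies. Therefore $z(s)\in X$ for almost every $s$, and $\|z(s_n)\|_X\to0$ along some sequence $s_n\to-\infty$. In particular $\cE(s_n)\to NE_0$.

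\emph{Step 3: monotonicity.} As in \cite{KM}, move the vertex of the similarity variables to $t=-\epsilon$. The new function $w$ is compactly supported in $\Hy$, so \eqref{lyap} applies. At a fixed time $t$, the density of the new functional with respect to ${\rm d}x$ is bounded, uniformly in $\epsilon$, by a multiple of
\[
 \big(|u_t+u_r|^2+|\nabla_{\!\perp}u|^2+u^2+u^6\big)m^{-1/2}+u_r^2.
\]
This is integrable whenever $z\in X$. Let $\epsilon\to0$, using dominated convergence at the times $s_n$ and $s$, and Fatou's lemma for the dissipation. Then let $n\to\infty$. This proves \eqref{purelyap}.

\emph{Step 4: the unstable modes.} By \eqref{key} and continuity, $\cN\lesssim|a|+|h|$ for all $s\leq s_1$, where $s_1$ is very negative. We use the time $T=\int_s^{s_1}|a|^{-2}\in[0,\infty)$. By Lemma \ref{ode} we may assume $|\partial_T\log|a|^2|\leq\kappa/4$. Integrate the equation for $h_j^+$ backward from $s_1$, and the equation for $h_j^-$ forward from $-\infty$. Since $\mu_j\leq|a|^2$ and $h$ is bounded,
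\[
 |h(T)|\lesssim e^{-\kappa T}+\sup_{T'\geq0}e^{-\kappa|T-T'|/2}\big(|a|^2+|h|^2\big)(T').
\]
Thus $S(T)=\sup_{T'}e^{-\kappa|T-T'|/2}|h(T')|$ satisfies
\[
 S(T)\lesssim e^{-\kappa T/2}+|a(T)|^2+S(T)\sup|h|.
\]
The last term can be absorbed, and $e^{-\kappa T/2}=o(|a(T)|^2)$. Hence $|h|=O(|a|^2)$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{main}]
Proposition \ref{purebounds} and \eqref{key} give
\begin{equation}\label{necessary}
 a\cdot\Gamma(\ell)a\geq\big(\tfrac12-o(1)\big)|a|^2,\qquad s\to-\infty.
\end{equation}
Since $a\neq0$, it follows that $\varrho(\ell)\geq1/2$.
\end{proof}

For $N=2$, \eqref{necessary} says that $a_1a_2\gtrsim a_1^2+a_2^2$. So the signs agree and the sizes are comparable. This is the last assertion of Theorem \ref{rate}.

\section{Dynamics of positive bubbles}

From now on $\varrho(\ell)\geq1/2$, so that $N\geq2$, and all signs are positive. We treat pure solutions together with the approximating solutions of Section 6.

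\subsection{Admissible solutions}

Let $\mathbf T$ be the symmetric, divergence-free energy-momentum tensor. Here $\mathbf T^{00}$ is the energy density, and
\[
 \mathbf T^{0i}=-u_t\partial_iu,\qquad\mathbf T^{il}=\partial_iu\,\partial_lu-\delta_{il}\Big(\frac12|\nabla u|^2-\frac12u_t^2-\frac16u^6\Big).
\]
The energy, momentum and velocity of the $j$-th bubble are defined by
\[
 (E_j,\Pi_j)=\int\chi_j(x/t)\,(\mathbf T^{00},\mathbf T^{01},\mathbf T^{02},\mathbf T^{03})\dd x,\qquad V_j=\Pi_j/E_j.
\]
We have $(E_j,\Pi_j)=\gamma_jE_0(1,\ell_j)+o(1)$.

\paragraph{Prepared data} Let $q$ be a configuration near $\ell$, let $\alpha>0$ be small, and let $\beta\in\Rm^N$ satisfy $|\beta|\leq2\alpha^{3/2}$. Put $\mu_j^0=\alpha^2\be_j(q)^2$, and let $\xi_j^0$ be the coordinate \eqref{xi} for $(\mu_j^0,q_j)$. Choose $\Xi_j\in C_c^\infty(\Rm^3)$, uniformly in $q$, with
\[
 \la\Xi_j,\Phi_i\ra=0,\qquad\la\Xi_j,\cL\psi^+_{q_j}\ra=-\kappa.
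\]
This is possible because $\cL\psi^+_{q_j}$ is nonzero and orthogonal to every $Z_i$, so it is not a combination of the $\Phi_i$. Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We call the following data \emph{prepared}:
\begin{equation}\label{data}
 w=\chi_0\big(d(y,0)-|\log\alpha|\big)\sum_jB_{\mu_j^0,q_j}+\sum_j\beta_j(\mu_j^0)^{-1/2}\Xi_j(\xi_j^0),\qquad w_s=0.
\end{equation}

\begin{lemma}\label{prepared}
For prepared data, $\bd\to0$ as $\alpha+|q-\ell|\to0$. Moreover,
\begin{gather*}
 a=\alpha\be(q)+O(\alpha^3),\qquad p=q+O(\alpha^4),\qquad h^+=\beta+O(\alpha^2),\\
 \|\ve\|_{H^1}+|h^-|+|V-p|\lesssim\alpha^{3/2},\\
 \cE=NE_0+2\pi\alpha^2\big(\tfrac12-\varrho(q)\big)+o(\alpha^2)\qquad\text{as }\alpha\to0.
\end{gather*}
\end{lemma}
\begin{proof}
Take $t=1$ and write $d=d(y,0)$. Outside $K$ we have $|\nabla_yv|\lesssim\alpha e^{d}$, while the shell $\{n<d<n+1\}$ has Euclidean volume $O(e^{-2n})$. So this region contributes $O(\alpha^2|\log\alpha|)$ to $\|\vec u\|_\cH^2$. With \eqref{inner}, this gives $\bd\to0$.

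The parameters $(\mu_j^0,q_j)$ satisfy \eqref{orth} up to an error $O(\alpha^2\mu_j^0)$. Hence the true parameters differ from them by $O(\alpha^2\mu_j^0)$, which changes $B_j$ by $O(\alpha^2)$ in $H^1$. The truncation costs $O(\alpha^{3/2})$ in $H^1(\Hy)$. The claims on $a,p,h,\ve$ follow, and \eqref{JB} gives the claim on $\cE$.

Finally we use \eqref{inner} and $u_t=-\Lambda u$. On the support of $\chi_j$, the data differ from $\bW(q_j,\mu_j^0/\gamma_{q_j},q_j)$ by a term of norm $O(\alpha^{3/2})$ and a term $(f,g)$ with
\[
 |f|\lesssim\alpha,\qquad|\nabla f|+|g|\lesssim\frac{\alpha}{\alpha^2+|x-q_j|}.
\]
The latter changes $(E_j,\Pi_j)$ by $O(\alpha^2|\log\alpha|)$. The momentum of the exact bubble is $q_j$ times its energy, and its tail contributes $O(\alpha^2)$. Thus $V_j=q_j+O(\alpha^{3/2})$.
\end{proof}

Fix $C_*\geq3$ so that prepared data satisfy $|h^-|<(C_*-1)|a|^{3/2}$. We call a solution \emph{admissible} on an interval with left endpoint $s_0$ if the following hold.
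\begin{itemize}
 \item Either $s_0=-\infty$ and the solution is pure, or it has prepared data at $s_0$.
 \item On the interval, $\bd\leq\eta_0$ and $|h|\leq C_*|a|^{3/2}$.
 \item For almost every $s$, we have $z(s)\in X$ and $\cE(s)+\int_{s_0}^s\|w_s\|_{L^2}^2\leq NE_0$.
\end{itemize}
By Proposition \ref{purebounds}, a pure solution is admissible near $-\infty$. By \eqref{key}, an admissible solution satisfies
\begin{equation}\label{basic}
 \cN(s)^2+\|z(s)\|_X^2+\int_{s_0}^s\|w_s\|_{L^2}^2\lesssim|a(s)|^2
\end{equation}
for almost every $s$. The bounds on the first and third terms hold for all $s$ by continuity.

\begin{lemma}\label{holder}
Let $u$ be admissible, with $\eta_0$ small. Let $r>0$ be small, let $|s-s'|\leq r$, and let $M$ be the maximum of $|a|$ between $s$ and $s'$. Then
\begin{equation}\label{equi}
 |a(s)-a(s')|\leq(Cr^{1/2}+C_rM)M.
\end{equation}
Moreover, for all $s'\leq s$,
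\begin{equation}\label{past}
 e^{-C(s-s')}|a(s)|\lesssim|a(s')|\lesssim(1+s-s')^{1/2}|a(s)|.
\end{equation}
\end{lemma}
\begin{proof}
Take a function $f$ supported in $\{r/2<d(y,p_j(s))<r\}$ with $\la G_{p_j(s)},f\ra=1$ and $|f|\lesssim r^{-2}$. Then $\|f\|_{L^{6/5}}\lesssim r^{1/2}$ and $\|f\|_{L^2}\lesssim r^{-1/2}$. Since $|p_j'|\lesssim M$, \eqref{basic} gives
\[
 \la w(s'),f\ra=a_j(s')+O(r^{1/2}M)+O_r(M^2),\qquad|\la w(s)-w(s'),f\ra|\lesssim r^{1/2}M.
\]
This proves \eqref{equi}. Fix $r$ small and then $\eta_0$ small. Then $M\leq2|a(s')|$, and iteration gives the first inequality in \eqref{past}. The same test function gives $|a|\lesssim\|w\|_{L^2(K)}$ at every time. Therefore
\[
 |a(s')|\lesssim\|w(s)\|_{L^2(K)}+(s-s')^{1/2}\Big(\int_{s'}^s\|w_s\|_{L^2}^2\Big)^{1/2},
\]
and \eqref{basic} gives the second inequality.
\end{proof}

\begin{lemma}\label{motion}
An admissible solution satisfies $|V'|\lesssim|a|^2$ and $|V-p|\lesssim|a|^{3/2}$. If $\varrho(\ell)=1/2$ and $\bd(s)$ is small enough, then also
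\begin{equation}\label{force}
 \frac{\rm d}{{\rm d}s}\varrho(V(s))\gtrsim|a(s)|^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde\chi_j(x,t)=\chi_j(x/t)$. The conservation laws give
\begin{equation}\label{flux}
 (E_j,\Pi_j)'=t\int\mathbf T\,\nabla_{t,x}\tilde\chi_j\dd x=O(|a|^2),
\end{equation}
because $(w,w_s)=O(|a|)$ in $H^1\times L^2$ on the support of $\nabla\chi_j$. In the same way, $X_j=\int\tilde\chi_j(x/t)\,\mathbf T^{00}\dd x$, where $x/t$ is now a multiplying factor, satisfies $X_j'+X_j=\Pi_j+O(|a|^2)$. Also,
\[
 |X_j-p_jE_j|\lesssim\int\chi_j|y-p_j|\big(|\nabla B_j|^2+B_j^6\big)\dd V+|a|^2\lesssim|a|^{3/2},
\]
since the integral is $O(\mu_j|\log\mu_j|)$. Now $(X_j-\Pi_j)'+(X_j-\Pi_j)=O(|a|^2)$. Integrate from $s_0$, using \eqref{past} and, if $s_0$ is finite, Lemma \ref{prepared}. This gives $|X_j-\Pi_j|\lesssim|a|^{3/2}$ and proves the first two claims.

Let $\varrho(\ell)=1/2$. The matrix $\frac12-\Gamma(\ell)$ is then nonnegative, with kernel spanned by $\be=\be(\ell)$. So \eqref{key} gives $a=|a|(\be+o(1))$ and $\|z\|_X=o(|a|)$. Therefore
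\[
 (E_j,\Pi_j)'=|a|^2(\mathcal F_j+o(1)),
\]
where $\mathcal F_j$ is the expression in \eqref{flux} for the quadratic part of $\mathbf T$ and the function $u_*=\tau^{-1/2}\sum_i\be_iG_{\ell_i}$.

The function $u_*$ solves the free wave equation off the lines $x=\ell_it$, and its tensor is homogeneous of degree $-3$. Hence $\mathcal F_j$ does not depend on the choice of $\chi_j$. The integrand is homogeneous of degree $-4$, so its integral over $\{t=1\}$ equals its integral over $\{\tau=1\}$. Thus $\mathcal F_j$ is a Lorentz vector, and we may compute it in the frame where $\ell_j=0$. There $u_*=\be_j(t-r)^{1/2}/r+F$, with $F$ smooth near the line $r=0$. Take for $\tilde\chi_j$ the indicator function of $\{r<\epsilon t\}$. The spatial components of $\mathcal F_j$ become
\[
 \int_{r=\epsilon,\ t=1}\Big(\epsilon\mathbf T^{0i}-\sum_l\mathbf T^{il}\frac{x_l}r\Big)\dd S.
\]
The terms not involving $F$ vanish by oddness. As $\epsilon\to0$, the others tend to
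\[
 4\pi\be_j\nabla F(0,1)=4\pi\be_j\sum_{i\neq j}\be_i\nabla G_{\ell_i}(\ell_j)=2\pi\nabla_{p_j}\varrho(\ell).
\]
The map $(E,\Pi)\mapsto\Pi/E\in\Hy$ commutes with Lorentz transformations. It follows that $V'=|a|^2(2\pi E_0^{-1}\nabla\varrho(\ell)+o(1))$, with the gradient taken in $\Hy^N$.

It remains to see that $\nabla\varrho(\ell)\neq0$. Choose $j$ with $|\ell_j|$ maximal. Each $\nabla G_{\ell_i}(\ell_j)$ points along the segment from $\ell_j$ to $\ell_i$, hence strictly into the ball $\{|y|\leq|\ell_j|\}$. So the sum above is not zero.
\end{proof}

\subsection{The virial identity}

If $s_0$ is finite, we extend $w$, $a$ and $p$ to $s<s_0$ by their values at $s_0$. The scaling of (CP1) is translation in $s$, so we may put the final time at $s=0$.

\begin{proposition}\label{limit}
Let $c_0>0$. Let $u_n$ be admissible from $s_0^n$ to $0$, with $\min_ja_{n,j}\geq c_0|a_n|$ throughout and $\alpha_n:=|a_n(0)|\to0$. Along a subsequence, $s_0^n\to s_0\in[-\infty,0]$, and
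\[
 p_n\to p^\infty,\qquad a_n/\alpha_n\to A
\]
locally uniformly on $(-\infty,0]$. Here $p^\infty$ is constant and $A$ is continuous and positive. With $\cM$ defined by $p^\infty$:
\begin{itemize}
 \item[(a)] $\cM A\geq0$ on $(s_0,0)$;
 \item[(b)] if $s_0^n=-\infty$ and $\sup_{s\leq0}\bd_n(s)\to0$, then $\cM A=0$.
\end{itemize}
\end{proposition}
\begin{proof}
The convergence and positivity follow from Lemmas \ref{holder} and \ref{motion}. These lemmas also give, on bounded intervals,
\begin{equation}\label{drift}
 |p_n(s)-p_n(0)|=O(\alpha_n^{3/2}).
\end{equation}
Write $G_j=G_{p_j^\infty}$. By \eqref{basic} and \eqref{past} we may assume that $z_n/\alpha_n\rightharpoonup z_\infty=(\ve_\infty,\partial_sw_\infty)$ in $L^2_{\rm loc}({\rm d}s;X)$, where
\[
 w_\infty=\sum_jA_j(s)G_j+\ve_\infty
\]
is the weak limit of $w_n/\alpha_n$. We may also assume that the measures $\alpha_n^{-2}(\partial_sw_n)^2\dd V\dd s$ converge weakly to a measure $\varpi$ on $(-\infty,0)\times\Hy$. Let $\varpi_j$ be its restriction to the line $y=p_j^\infty$. The main point of the proof is the identity
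\begin{equation}\label{trapped}
 \varpi_j=2\pi A_j(\cM A)_j\dd s\qquad\text{on }(s_0,0),
\end{equation}
which implies (a).

\emph{Step 1: the limit is a retarded field.} Let $u_\infty=\tau^{-1/2}w_\infty$, extended by zero outside the cone. Let $(x^j,t_j)$ be the rest frame of $p_j^\infty$, and put
\[
 r_j=|x^j|,\qquad f_j(t_j)=t_j^{1/2}A_j\big(\log t_j+\varphi(p_j^\infty)\big),
\]
with $f_j=0$ for $t_j\leq0$. We claim that
\begin{equation}\label{source}
 \Box u_\infty=4\pi\sum_jf_j(t_j)\delta(x^j),\qquad t<1.
\end{equation}
We have $u^5\dd x\dd t=t^{3/2}m^{3/4}w^5\dd V\dd s$. Since $m^{3/4}\in L^6\cap L^\infty(\Hy)$,
\[
 \int\Big|w^5-\sum_jB_j^5\Big|m^{3/4}\dd V\lesssim\|B^4\|_{L^{6/5}}\|\ve\|_{L^6}+\|\ve\|_{L^6}^5+\sum_{i\neq j}\int B_i^4B_j\dd V\lesssim|a|^2.
\]
So the nonlinearity, divided by $\alpha_n$, converges to the right side of \eqref{source} for $s>s_0$.

For $s<s_0^n$ the function $u_n$ is homogeneous. The pair $\vec u_n$ has no jump at $s_0^n$, because $\partial_sw_n=0$ there. If $s_0$ is finite, Lemma \ref{prepared} shows that these homogeneous functions, divided by $\alpha_n$, converge to
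\[
 \tau^{-1/2}\sum_jA_j(s_0)G_j=\sum_jA_j(s_0)\frac{(t_j-r_j)_+^{1/2}}{r_j}.
\]
By homogeneity the convergence holds in $C^2_{\rm loc}$ in $t>0$, with values in distributions. This gives \eqref{source} for $0<t<1$. Finally $\|w_\infty(s)\|_{L^2}\lesssim(1+|s|)^{1/2}$, so $\iint_{t<\epsilon}|u_\infty|=o(\epsilon^2)$ and there is no source at the vertex.

A solution of \eqref{source} that vanishes for $t<0$ is unique. Hence
\begin{equation}\label{retarded}
 u_\infty=\sum_j\frac{f_j(t_j-r_j)}{r_j},\qquad\text{that is,}\qquad w_\infty=\sum_jA_j\big(s-D_j(y)\big)G_j.
\end{equation}

\emph{Step 2: regularity of $A$.} Fix $j$, work in its rest frame and drop the index. Near the line $r=0$ we have $u_\infty=f(t-r)/r+F$, where $F$ is a continuous free wave. So the spherical mean $\bar u$ of $u_\infty$ satisfies
\begin{equation}\label{mean}
 r\bar u=f(t-r)+\frac12\int_{t-r}^{t+r}F(0,t')\dd t'.
\end{equation}
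The function $(t\partial_t+\Lambda)u_\infty=\tau^{-1/2}\partial_sw_\infty$ is locally in $L^2$. By \eqref{mean}, so is $f'$. Thus $A\in H^1_{\rm loc}(-\infty,0)$. It follows that, near the line,
\begin{equation}\label{reg}
 \partial_tu_\infty\in L^2_{t,x},\qquad u_\infty-f(t)/r\in L^2_tH^1_x.
\end{equation}

\emph{Step 3: proof of \eqref{trapped}.} We write $u_n$ in the rest frame of $p_{n,j}(0)$. These frames converge to the frame of Step 2. Let $\vartheta(t)$ be a test function supported in the range of proper times that corresponds to $(s_0,0)$. For small $R$, let $\chi(r)$ be nonincreasing, with $\chi=1$ for $r\leq R^2$, $\chi=0$ for $r\geq R$, and $|r\chi'|\lesssim1/|\log R|$. Multiplying (CP1) by $\vartheta\chi\Lambda u$ gives
\begin{equation}\label{virial}
 \iint\vartheta\chi u_t^2=\iint\vartheta'\chi u_t\Lambda u-\iint\vartheta r\chi'\Big(\mathfrak q(u)+\frac{u^6}6\Big),
\end{equation}
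where
\[
 \mathfrak q(u)=\frac12u_t^2-\frac12|\nabla_{\!\perp}u|^2+\frac{u_r(ru)_r}{2r}.
\]
We apply this to $u_n$, divide by $\alpha_n^2$, and let first $n\to\infty$ and then $R\to0$.

On the support of $\vartheta\chi$ we have $r\lesssim d(y,p_{n,j}(s))+O(\alpha_n^{3/2})$, by \eqref{drift}. With \eqref{inner} and \eqref{basic}, this gives $\|\Lambda u_n\|_{L^2_{t,x}}\lesssim R^{1/2}\alpha_n+o(\alpha_n)$ there. Also $tu_t=\tau^{-1/2}w_s-\Lambda u$. Hence the first term on the right of \eqref{virial} disappears in the limit. Since ${\rm d}x\dd t=\tau^4\dd V\dd s$, the left side tends to $\int\vartheta t\dd\varpi_j$.

In the region $R^2\leq r\leq R$ the term $u_n^6/\alpha_n^2$ tends to zero in $L^1$. The difference $u_n/\alpha_n-u_\infty$ tends to zero there weakly in $H^1_{t,x}$ and strongly in $L^2$. The upper limit of its $H^1_{t,x}$ norm is bounded independently of $R$. Indeed,
\[
 w_n/\alpha_n-w_\infty=\ve_n/\alpha_n-\ve_\infty+o(1)\qquad\text{in }L^2_sH^1_y
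\]
on this region, and \eqref{basic} bounds both $\ve_n/\alpha_n$ and the $s$-derivatives on all of $K$. So we may replace $\mathfrak q(u_n/\alpha_n)$ by $\mathfrak q(u_\infty)$, at the cost of $O(1/|\log R|)$.

By \eqref{reg} and Hardy's inequality, $\mathfrak q(u_\infty)+f(t)(ru_\infty)_r/(2r^3)$ is integrable up to $r=0$. By \eqref{mean}, the right side of \eqref{virial} therefore has the limit
\[
 \lim_{R\to0}2\pi\iint\vartheta f\chi'(r)(r\bar u)_r\dd r\dd t=2\pi\int\vartheta f\big(f'-F(0,t)\big)\dd t.
\]
By \eqref{retarded} we have $f(f'-F(0,t))=A_j(\cM A)_j$, and ${\rm d}t=t\dd s$ on the line. This proves \eqref{trapped} and (a).

\emph{Step 4: no energy is trapped.} Assume the hypotheses of (b), so that $p^\infty=\ell$. If $\varrho(\ell)=1/2$, then \eqref{key} gives $z_n/\alpha_n\to0$. Hence $\varpi_j=0$, and (b) follows.

Let $\varrho(\ell)>1/2$. By (a) and \eqref{H2}, $A$ decays exponentially at $-\infty$. By \eqref{basic} we have $\varpi_j\lesssim|A|^2\dd s$, so \eqref{trapped} gives $|\cM A|\lesssim|A|/c_0$. Thus $A\in H^1(-\infty,0)$. Put
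\[
 \cE_\infty=2\pi A\cdot\big(\tfrac12-\Gamma\big)A+\tfrac12\|z_\infty\|_X^2.
\]
We claim that the field \eqref{retarded} satisfies
\begin{equation}\label{linear}
 \cE_\infty(s)+\int_{-\infty}^s\|\partial_sw_\infty\|_{L^2}^2=4\pi\int_{-\infty}^sA'\cdot\cM A.
\end{equation}
It suffices to prove this for smooth $A$ vanishing near $-\infty$. The identity then shows that $A\mapsto z_\infty(s)$ and $A\mapsto\partial_sw_\infty$ are bounded from $H^1$ to the relevant spaces, so it extends by density.

For such $A$, the function $w=w_\infty$ has compact support at each time. The function $\ve_\infty$ is smooth in polar coordinates $(r,\omega)$ around $\ell_j$, and as $r\to0$ it tends to
\[
 -A_j'(s)(1+b\cdot\omega)+\sum_{i\neq j}\Gamma_{ji}\big(A_i(s-D_{ji})-A_i(s)\big).
\]
Let $\bar\ve_j$ be the mean of this limit over $\omega$. Away from the points $\ell_j$,
\[
 mw_{ss}-2b\cdot\nabla w_s+(1-\dv b)w_s+P\ve_\infty=0.
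\]
Multiply by $w_s=\sum A_j'G_j+\partial_s\ve_\infty$, and integrate outside balls of radius $r\to0$ around these points. The boundary term $\int(b\cdot\omega)w_s^2\dd S$ tends to zero, because $w_s=A_j'/r+O(1)$ and $b(\ell_j)\cdot\omega$ is odd. By Green's formula, $\int G_jP\ve_\infty\dd V\to4\pi\bar\ve_j$. Hence
\[
 \frac12\frac{\rm d}{{\rm d}s}\|z_\infty\|_X^2+\|w_s\|_{L^2}^2=-4\pi\sum_jA_j'\bar\ve_j.
\]
Adding the derivative of $2\pi A\cdot(\frac12-\Gamma)A$ gives \eqref{linear}.

We now pass to the limit in the Lyapunov inequality, using \eqref{expansion}. The forms $\tilde\cQ_n=\cQ_n+C\cR_n$ are nonnegative, so
\[
 \tilde\cQ_n(z_n/\alpha_n)\geq2\tilde\cQ_n(z_n/\alpha_n,z_\infty)-\tilde\cQ_n(z_\infty).
\]
On a fixed element of $X$, both $\cR_n$ and the potential term of $\cQ_n$ tend to zero, since the bubbles concentrate. Also $\cR_n(z_n)=o(\alpha_n^2)$. Hence $\liminf\int_I\cQ_n(z_n/\alpha_n)\geq\int_I\|z_\infty\|_X^2$ for every bounded interval $I$. We obtain, for almost every $s$,
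\[
 \cE_\infty(s)+\varpi\big((-\infty,s)\times\Hy\big)\leq0.
\]
By weak lower semicontinuity and mutual singularity, $\varpi\geq(\partial_sw_\infty)^2\dd V\dd s+\sum_j\varpi_j$. Inserting \eqref{trapped} and \eqref{linear} gives
\[
 \int_{-\infty}^s\big(A'+\tfrac12A\big)\cdot\cM A\leq0.
\]
But $A'+A/2\geq\cM A\geq0$ in each component. Therefore $\cM A=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Replacing $u$ by $-u$ if needed, we assume that the signs are positive. Let $s_n\to-\infty$, and apply Proposition \ref{limit}(b) to the translates of $w$ by $s_n$. By Lemma \ref{delay}, the only possible limit is $A^*/|A^*(0)|$. Hence, as $s\to-\infty$,
\[
 \frac{a(s+s')}{|a(s)|}\to\frac{A^*(s')}{|A^*(0)|},\qquad A_j^*(s')=c_j\gamma_j^{-k}e^{ks'},\quad k=\nu-\tfrac12,
\]
locally uniformly in $s'\leq0$. So $\Theta(t)=t^{-2k}|a(\log t)|^2/|A^*(0)|^2$ is slowly varying. The formula for $\lambda_j$ follows from \eqref{lambda}.
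\end{proof}

\section{Construction of pure solutions}

If $\varrho(\ell)>1/2$ we take $q=\ell$. If $\varrho(\ell)=1/2$ we take $q$ close to $\ell$ with $\varrho(q)>1/2$, which is possible since $\nabla\varrho(\ell)\neq0$. We solve (CP1) forward from the prepared data \eqref{data} at $s=0$. For $\alpha$ small, depending on $q$, Lemma \ref{prepared} gives
\begin{equation}\label{below}
 \cE(0)<NE_0.
\end{equation}
The solution stays compactly supported in $\Hy$, so \eqref{lyap} holds. Thus the third condition of admissibility is automatic.

\begin{lemma}\label{improve}
There is $c_0>0$, smaller than $\frac12\min_j\be_j(q)$ for all $q$ near $\ell$, with the following properties. Suppose that the solution is admissible on $[0,s]$ and that $\min_ja_j\geq c_0|a|$ there.
\begin{itemize}
 \item[(i)] If $|a(s)|$ is small enough, then $\min_ja_j(s)\geq2c_0|a(s)|$.
 \item[(ii)] For each $L\geq D$ there is $\delta_L>0$ such that, if $s\geq L$ and $|a(s)|\leq\delta_L$, then
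 \[
  |a(s)|\geq\tfrac12c_1e^{k(p(s))L}|a(s-L)|.
 \]
 \item[(iii)] The remainder $\vec g=\vec u(t)-\sum_j\bW(\ell_j,\mu_jt/\gamma_j,tp_j)$ tends to zero in $\cH$ as $|a(s)|+|p(s)-\ell|+\alpha+|q-\ell|\to0$. Hence so does $\bd(s)$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider any sequence of such solutions with $|a(s)|\to0$. Translate $s$ to $0$, and let $A$ be a limit given by Proposition \ref{limit}. If $s_0\leq-D$, then \eqref{H2} and \eqref{past} give $\min_jA_j(0)\gtrsim|A(-D)|\gtrsim1$. If $s_0>-D$, then \eqref{H1}, Lemma \ref{prepared} and \eqref{past} give $A_j(0)\gtrsim A_j(s_0)\gtrsim|A(s_0)|\gtrsim1$. These constants do not depend on $c_0$. So (i) holds, by contradiction, once $c_0$ is small. In the same way (ii) follows from \eqref{H2}.

For (iii), $\|\vec g\|_\cH$ is small since $\bd\leq\eta_0$. By \eqref{inner} and \eqref{basic}, $\vec g$ tends to zero on $tK$ in $(\dot H^1\cap L^6)\times L^2$. The bubbles concentrate inside $tK$, so $E(\vec u)=\sum\gamma_jE_0+E(\vec g)+o(1)$. On the other hand, conservation of energy and Lemma \ref{prepared} give $E(\vec u)=\sum\gamma_jE_0+o(1)$. Thus $\|\vec g\|_\cH^2\lesssim E(\vec g)=o(1)$.
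\end{proof}

Fix a small $\delta>0$, and let $\alpha$ and $|q-\ell|$ be much smaller than $\delta$. Let $s_*=s_*(\beta)$ be the first time $s\geq0$ at which
\begin{equation}\label{exit}
 |h^+|\geq|a|^{3/2}\qquad\text{or}\qquad|a|+|p-\ell|\geq\delta.
\end{equation}
If there is no such time, we put $s_*=\infty$.

\paragraph{The bootstrap} Suppose $s_*>0$. We claim that up to time $s_*$ the solution exists, is admissible, and satisfies $\min_ja_j\geq c_0|a|$. As long as these properties hold, $\mu_j\simeq|a|^2$ and $\cN\lesssim|a|$. If $\delta$ is small, Lemma \ref{ode} then gives, for each sign,
\begin{equation}\label{trans}
 \pm\frac{\rm d}{{\rm d}s}\frac{|h^\pm|^2}{|a|^3}>0\qquad\text{whenever }|h^\pm|\geq|a|^{3/2}.
\end{equation}
So the bound $|h^-|<(C_*-1)|a|^{3/2}$ persists. The bounds on $\bd$ and on $\min_ja_j$ are strictly improved by Lemma \ref{improve}. By \eqref{past}, the sizes are bounded below on bounded time intervals. There $\vec u$ stays within $\eta_*$ of a compact set, so the solution can be continued. This proves the claim.

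\begin{lemma}\label{clock}
Let $I(s)=\int_0^s|a|^2$. Then $s_*<\infty$ and $I(s_*)\lesssim1$. For $0\leq s\leq s_*$,
\begin{equation}\label{Ibounds}
 |a(s)|^2\lesssim I(s)+\alpha^2,\qquad|p(s)-q|\lesssim I(s)+|a(s)|^{3/2}+\alpha^{3/2}.
\end{equation}
For each $\epsilon>0$ there is $\delta'>0$, independent of $\alpha,\beta,q$, such that if $\alpha\leq\delta'$ then
\begin{equation}\label{noslow}
 I(s)\geq\epsilon\quad\Longrightarrow\quad|a(s)|\geq\delta'.
\end{equation}
\end{lemma}
\begin{proof}
The bounds \eqref{Ibounds} follow from \eqref{past} and Lemma \ref{motion}.

Suppose first that $\varrho(\ell)>1/2$. Fix $L\geq D$ with $c_1e^{k(\ell)L/2}\geq4$. Take $\delta\leq\delta_L$ so small that $k(p)\geq k(\ell)/2$ for $|p-\ell|\leq\delta$. Lemma \ref{improve}(ii) gives $|a(s-L)|\leq|a(s)|/2$ for $s\geq L$. With \eqref{past}, this yields $I(s)\lesssim|a(s)|^2$. This proves \eqref{noslow} and the bound on $I$.

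Now let $\varrho(\ell)=1/2$. By Lemma \ref{improve}(iii), the estimate \eqref{force} applies if $\delta$ is small. Integrating it gives
\[
 \varrho(p(s))-\tfrac12\geq cI(s)-C|a(s)|^{3/2}-C\alpha^{3/2}.
\]
In particular $I\lesssim1$. Moreover there is $k_\epsilon>0$ such that $k(p(s))\geq k_\epsilon$ whenever $I(s)\geq\epsilon/2$ and $|a(s)|,\alpha\leq\delta'$, provided $\delta'$ is small. Fix $L\geq D$ with $c_1e^{k_\epsilon L}\geq4$. By \eqref{past}, the integral of $|a|^2$ over $[s-L,s]\cap[0,\infty)$ is at most $C_L|a(s)|^2$. Decrease $\delta'$ so that $\delta'\leq\delta_L$ and $2C_L\delta'^2<\epsilon/2$.

Suppose that $I(s)\geq\epsilon$ and $|a(s)|<\delta'$. By induction with Lemma \ref{improve}(ii), for every integer $i\geq0$,
\[
 s-iL>0,\qquad I(s-iL)\geq\epsilon-C_L\delta'^2\sum_{l<i}4^{-l}\geq\frac\epsilon2,\qquad|a(s-iL)|\leq2^{-i}\delta'.
\]
This is impossible for large $i$, which proves \eqref{noslow}.

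In both cases, \eqref{key}, \eqref{lyap} and \eqref{below} give $|a(s)|^2\gtrsim NE_0-\cE(0)>0$. Since $I$ is bounded, $s_*$ is finite.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{main}]
We first show that, for some $\beta$, the second alternative in \eqref{exit} holds at $s_*$. Suppose not. By \eqref{trans} and continuous dependence on the data, $s_*$ is then a continuous function of $\beta$. Hence
\[
 \beta\mapsto h^+(s_*)/|h^+(s_*)|
\]
maps the ball $\{|\beta|\leq2\alpha^{3/2}\}$ continuously to the unit sphere. On the boundary of the ball, $s_*=0$ and $h^+=\beta+O(\alpha^2)$. So the boundary map has degree one, a contradiction.

Choose such a $\beta$ along a sequence $q_n\to\ell$, $\alpha_n\to0$ satisfying \eqref{below}. At the time $s_*$ we have $|a|+|p-\ell|=\delta$. By \eqref{Ibounds}, $I(s_*)$ is bounded below independently of $n$. By \eqref{noslow}, so is $|a(s_*)|$. Then \eqref{past} shows that $s_*\to\infty$.

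Rescale the solutions so that $s_*$ becomes $0$. We obtain solutions $u_n$ on intervals $[t_n,1]$ with $t_n\to0$. By \eqref{noslow} and the bound on $I$, the set where $I\geq\epsilon$ is an interval ending at $0$ whose length is bounded independently of $n$. With \eqref{Ibounds} this gives
\begin{equation}\label{uniform}
 \lim_{s\to-\infty}\ \limsup_{n\to\infty}\big(|a_n(s)|+|p_n(s)-\ell|\big)=0.
\end{equation}

On each compact subinterval of $(0,1]$, the sizes $\mu_{n,j}$ are bounded below, and the parameters are uniformly Lipschitz. Along a subsequence they converge locally uniformly to functions $\mu_j>0$ and $p_j$, with $\mu_i\simeq\mu_j$. On the same subinterval, $\vec u_n$ stays within $\eta_*$ of a fixed compact set. By Section 2.1 we may assume that $\vec u_n(t)\rightharpoonup\vec u(t)$ for every $t\in(0,1]$, where $u$ is a solution. Lemma \ref{improve}(iii), \eqref{uniform} and weak lower semicontinuity give
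\[
 \Big\|\vec u(t)-\sum_j\bW(\ell_j,\mu_jt/\gamma_j,tp_j)\Big\|_\cH+\sum_j\big(\mu_j+|p_j-\ell_j|\big)\to0,\qquad t\to0^+.
\]
Thus $u$ is a pure $N$-bubble blow-up solution with positive signs and comparable sizes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonunique}]
Take the solution just constructed and extend it by zero to $t\leq0$. It is supported in $\{|x|\leq t\}$ and bounded in $\cH$, and $\vec u(t)\rightharpoonup0$ as $t\to0^+$. Test the equation on $\{t>t_1\}$ and let $t_1\to0^+$. The boundary terms tend to zero, and $u^5\in L^\infty L^{6/5}$. So the extension solves (CP1) in the sense of distributions.
\end{proof}

\end{document}
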